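\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\gF}{\mathfrak{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Or}{\mathcal{O}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\d}{\mathrm{d}}
\renewcommand{\Re}{\mathrm{Re}\,}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]

\begin{document}

\title[Hydrogen ground state energy to all orders]
{Expansion to all orders of the ground state energy of the Hydrogen atom in nonrelativistic QED, and Bethe's formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the ground state energy of the Pauli-Fierz Hamiltonian for the Hydrogen atom has an asymptotic expansion to all orders in the functions $\alpha^n\log^k\alpha^{-1}$, with coefficients independent of the fine structure constant $\alpha$. The electron may have spin, the ultraviolet cutoff is fixed, and there is no infrared regularization. The result follows from a joint expansion in $\alpha$ and $Z\alpha$. It implies that, up to an error $o(\alpha^5)$, the binding energy is the Bohr energy with the renormalized mass, corrected by Bethe's formula for the Lamb shift with an explicit cutoff constant.
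\end{abstract}

\maketitle

\section{Introduction}

We consider one nonrelativistic electron, bound by a fixed point nucleus of atomic number $Z$ and coupled to the quantized radiation field. We ask how its lowest energy $\Sigma$ depends on the fine structure constant $\alpha$.

The existence of a ground state for this system was proved by Bach, Fr\"ohlich and Sigal \cite{BFS} and by Griesemer, Lieb and Loss \cite{GLL}. Since $\Sigma$ lies at the edge of the continuous spectrum, regular perturbation theory does not apply to it. Bach, Fr\"ohlich and Pizzo \cite{BFP1,BFP2} constructed expansions of arbitrary length, whose coefficients depend on $\alpha$ and grow more slowly than any negative power of $\alpha$. Their ultraviolet cutoff is of the order of the Rydberg energy, so it shrinks like $\alpha^2$. Hasler and Herbst \cite{HH1,HH2} showed that in this scaling there is an asymptotic series in pure powers of $\alpha$. For other expansions in the coupling constant of a fixed particle system, see \cite{GH,BHL}.

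The problem changes when the cutoff is fixed, for instance at the rest energy of the electron as in Bethe's calculation of the Lamb shift \cite{Bethe}. The ratio of the cutoff to the level spacing then diverges as $\alpha\to0$. Hainzl and Seiringer \cite{HS} found the first order in $\alpha$ at fixed $Z\alpha$ and compared it with Bethe's formula. At fixed $Z$, however, their error term is larger than the whole binding energy. Let $\Sigma_0$ be the lowest energy without the nucleus. For $Z=1$ and a spinless electron, Barbaroux, Chen, Vougalter and Vugalter \cite{BCVV} obtained
\begin{equation}\label{eq:old}
 \Sigma_0-\Sigma=\tfrac14\alpha^2+e^{(1)}\alpha^3+e^{(2)}\alpha^4
 +e^{(3)}\alpha^5\log\alpha^{-1}+o(\alpha^5\log\alpha^{-1}).
\end{equation}
Barbaroux and Vugalter \cite{BV1} then expanded $\Sigma_0$ with error $\Or(\alpha^5)$. They concluded that the logarithm belongs to $\Sigma$, which therefore has no power series. With spin, the binding energy is known up to the order $\alpha^3$ \cite{BV2}. To our knowledge these are the most precise results available.

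Two questions remain. The first is what replaces the power series. In the physics literature, radiative level shifts are written as series in $\alpha$, $Z\alpha$ and $\log(Z\alpha)$, on the basis of formal calculations \cite{EGS}. The second is whether the model obeys Bethe's formula. This is a statement about the order $\alpha^5$, which lies beyond \eqref{eq:old}.

Here we answer both questions, with and without spin. We prove that $\Sigma$ has an expansion to all orders of the form used in physics, and we identify all terms of the binding energy up to and including the order $\alpha^5$. The expansion is asymptotic. We do not claim that it converges, nor that it is uniform in the cutoff.

The proof has three parts. First, with an infrared cutoff $\sigma$, we show that the energy is holomorphic in the disc $|\alpha|<\sigma^\epsilon$ for any $\epsilon>0$, uniformly for weak Coulomb potentials. We may thus take $\sigma$ to be any power of $\alpha$. This part adapts Pizzo's method of adding photons shell by shell \cite{Pizzo}. We use a bounded number of shells, and we switch on the Coulomb potential only when the shells reach the atomic energy scale. Second, we compare the atom with a free electron, by a quantitative version of an argument of Lieb and Seiringer \cite{LS}. Third, we show that the Rayleigh-Schr\"odinger recursion preserves a class of functions with expansions in powers and logarithms. This part uses Schwinger's formula for the Coulomb Green function \cite{Schwinger}, and ideas which go back to Hepp \cite{Hepp} and Melrose \cite{Melrose}.

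\section{The model}\label{S-model}

We take $\hbar=c=1$ and give the electron the bare mass $1/2$. The Hilbert space is $L^2(\R^3)\otimes\C^2\otimes\gF$, where $\gF$ is the symmetric Fock space of transverse photons. The field energy and momentum are $H_f=\d\Gamma(|k|)$ and $P_f=\d\Gamma(k)$. The vector potential is
$$
 A(x)=\sum_{\lambda=1,2}\int\frac{\kappa(|k|)}{2\pi|k|^{1/2}}\,\varepsilon_\lambda(k)
 \big(e^{ik\cdot x}a_\lambda(k)+e^{-ik\cdot x}a^*_\lambda(k)\big)\,\d k ,
$$
with orthonormal polarization vectors $\varepsilon_\lambda(k)\perp k$, and $B(x)=\mathrm{curl}\,A(x)$. The cutoff $\kappa$ is a measurable function with values in $[0,1]$. It equals $1$ on $[0,\Lambda_0]$ and $0$ on $(\Lambda,\infty)$, where $0<\Lambda_0\le\Lambda$. This covers sharp cutoffs and the cutoffs of \cite{BCVV,BV1}.

Write $P=-i\nabla_x$, $A=A(0)$ and $B=B(0)$. After conjugation by $e^{iP_f\cdot x}$, the Hamiltonians of the free electron and of the atom are
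\begin{equation}\label{eq:H}
 T=\ :(P-P_f-\sqrt\alpha A)^2:\,+\,\gamma\sqrt\alpha\,S\cdot B+H_f ,
 \qquad H=T-\frac{\beta}{|x|}.
\end{equation}
The colons denote normal ordering and $S$ is the vector of Pauli matrices. We take $\gamma=1$ for an electron with spin and $\gamma=0$ for a spinless one. The physical value of $\beta$ is $Z\alpha$, but we let $\alpha$ and $\beta$ vary independently. We set
$$
 \Sigma(\alpha,\beta):=\inf\mathrm{spec}(H),\qquad \Sigma_0(\alpha):=\Sigma(\alpha,0).
$$
The operator $T$ is the direct integral of the operators $T(p)$ on $\C^2\otimes\gF$ obtained by replacing $P$ with $p\in\R^3$. The normalized positive ground state of $-\Delta-\beta/|x|$ is denoted by $u_\beta$. Its energy is $-\beta^2/4$.

For $0<\sigma\le\Lambda$, define $H^\sigma$, $T^\sigma$ and $T^\sigma(p)$ by the same formulas, using only the Fock space of the photons with $\sigma\le|k|\le\Lambda$. Let $\Sigma^\sigma(\alpha,\beta)$ and $E^\sigma(\alpha,p)$ be the infima of the spectra of $H^\sigma$ and $T^\sigma(p)$. For fixed $\sigma,\beta>0$ they are analytic near $\alpha=0$, $p=0$. This follows from regular perturbation theory and the symmetries recalled in Section~\ref{S-bounds}. We write
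\begin{gather*}
 \Sigma^\sigma(\alpha,\beta)=\sum_{l\ge0}\cE^\sigma_l(\beta)\,\alpha^l,\qquad
 E^\sigma(\alpha,0)=\sum_{l\ge0}d^\sigma_l\,\alpha^l,\\
 m^\sigma(\alpha):=\frac1{\partial_{p_1}^2E^\sigma(\alpha,0)}=\sum_{l\ge0}m_l^\sigma\,\alpha^l .
\end{gather*}
The last quantity is the renormalized mass of the free electron, as in \cite{HiSp}. Note that $d_0^\sigma=0$ and $m_0^\sigma=1/2$.

Our first main result is the following.

\begin{theorem}[Expansion to all orders]\label{thm:main-1}
The limits $d_l=\lim_{\sigma\to0}d_l^\sigma$ and $m_l=\lim_{\sigma\to0}m_l^\sigma$ exist. There are real numbers $a_{ljk}$, depending only on $\kappa$ and $\gamma$, such that for every $N\ge2$
\begin{equation}\label{eq:main}
\begin{split}
 \Sigma(\alpha,\beta)={}&\sum_{l=1}^N d_l\,\alpha^l-\frac{\beta^2}2\sum_{l=0}^{N-2}m_l\,\alpha^l\\
 &+\sum_{\substack{l\ge1,\ j\ge4\\ l+j\le N}}\ \sum_{k=0}^{6l-2}
 a_{ljk}\,\alpha^l\beta^j\log^k\beta^{-1}
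 +\Or\big((\alpha+\beta)^{N+\frac12}\big)
\end{split}
\end{equation}
as $(\alpha,\beta)\to(0,0)$ with $\alpha,\beta\ge0$.
\end{theorem}

The three sums are the self-energy, the Bohr energy with the renormalized mass, and the Lamb shift. No relation between $\alpha$ and $\beta$ is assumed. We do not expect the bound $6l-2$ to be optimal.

The next result gives the leading term of the Lamb shift. Put $h=-\Delta-|x|^{-1}+\frac14$. One has $\|h^{1/2}\nabla u_1\|^2=\frac14$. The Bethe logarithm of the ground state is
$$
 \log k_0:=4\sum_{i=1}^3\la\partial_iu_1,\,h\log(4h)\,\partial_iu_1\ra ,
$$
understood as a quadratic form.

\begin{theorem}[Bethe's formula]\label{thm:main-2}
We have $a_{14k}=0$ for $k\ge2$, and
$$
 a_{141}=\frac4{3\pi},\qquad a_{140}=\frac2{3\pi}\,(C_\kappa-\log k_0),
$$
where
$$
 C_\kappa=\log4-\frac32-\int_0^\infty\frac{1-\kappa^2(\omega)}{\omega(1+\omega)^3}\,\d\omega
 +\gamma^2\int_0^\infty\kappa^2(\omega)\,\frac{\omega(1-2\omega)}{(1+\omega)^5}\,\d\omega .
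$$
Moreover,
$$
 m_1=\frac4{3\pi}\int_0^\infty\kappa^2(\omega)
 \Big(\frac1{1+\omega}+\frac{\gamma^2\omega^2}{(1+\omega)^3}\Big)\d\omega .
$$
\end{theorem}

Both theorems are proved in Section~\ref{S-proof}, using the bounds of Section~\ref{S-bounds}.

\begin{corollary}[The Hydrogen atom]\label{cor}
Fix $Z>0$. There are constants $c_{nk}$ such that for every $N\ge2$, as $\alpha\to0$,
$$
 \Sigma(\alpha,Z\alpha)=\sum_{n=1}^N\ \sum_{k=0}^{\max(0,\,6n-26)}c_{nk}\,\alpha^n\log^k\alpha^{-1}+o(\alpha^N).
$$
The binding energy satisfies
\begin{equation*}
\begin{split}
 &\Sigma_0(\alpha)-\Sigma(\alpha,Z\alpha)
 =\frac{(Z\alpha)^2}2\Big(\frac12+m_1\alpha+m_2\alpha^2+m_3\alpha^3\Big)\\
 &\qquad-\frac2{3\pi}\,\alpha(Z\alpha)^4\Big(\log(Z\alpha)^{-2}-\log k_0+C_\kappa\Big)
 +\Or(\alpha^6\log^{10}\alpha^{-1}).
\end{split}
\end{equation*}
\end{corollary}

\begin{proof}
Put $\beta=Z\alpha$ in \eqref{eq:main} and note that $l\le n-4$ in the logarithmic terms of order $n$. For the second formula, take $N=6$, subtract from the case $\beta=0$, and use Theorem~\ref{thm:main-2}.
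\end{proof}

For $Z=1$, our $\alpha^3$ term agrees with \cite{BV2}, where a missing factor $1/3$ in the earlier value of $e^{(1)}$ is corrected. For the logarithmic term of \eqref{eq:old} we find $e^{(3)}=-\frac{16}{3\pi}\|h^{1/2}\nabla u_1\|^2$, whereas \cite{BCVV,BV1} print the prefactor $-\frac1{3\pi}$. Our value is the one in Bethe's formula for mass $1/2$. The results of those papers are not used below.

\section{Resolvent and binding energy bounds}\label{S-bounds}

Let $g=\sqrt\alpha$. We allow $g$ to be complex, and we allow $p$ to be complex when $|p|<1/8$. Let $A'$, $B'$ and $H'_f$ be the parts of $A$, $B$ and $H_f$ which belong to a shell of photon momenta contained in $\{|k|\le b\}$, where $b\le\Lambda$. The usual estimates for creation and annihilation operators give
\begin{equation}\label{eq:field}
\begin{split}
 \|A'\psi\|+\|B'\psi\|&\le Cb^{\frac12}\|(H_f'+b)^{\frac12}\psi\|,\\
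 \|:\!A'^2\!:\psi\|&\le Cb\,\|(H_f'+b)\psi\| .
\end{split}
\end{equation}
The first bound holds separately for the creation and annihilation parts.

Put $\cN=1+(P-P_f)^2+H_f$, with $P$ replaced by $\Re p$ on a fibre. By \eqref{eq:field} and the identity $P_f\cdot A=A\cdot P_f$, the interaction is bounded by $C|g|\cN$ for $|g|\le1$, both as an operator and as a form. By Hardy's inequality, $|x|^{-1}$ is $\cN^{1/2}$-bounded. Hence, for small $|g|$ and $\beta\le1$, all our Hamiltonians have graph norms uniformly equivalent to that of $\cN$, and they depend holomorphically on $g$ and $p$. For small $\alpha\ge0$ and $\beta,\beta'\in[0,1]$ we also obtain
\begin{equation}\label{eq:crude}
 |\Sigma(\alpha,\beta)-\Sigma^\sigma(\alpha,\beta)|\le C\sigma^{\frac12},\qquad
 |\Sigma(\alpha,\beta)-\Sigma(\alpha,\beta')|\le C|\beta-\beta'| .
\end{equation}
Indeed, uncoupling the photons with $|k|<\sigma$ changes the form by at most $C\sigma^{1/2}\cN$. Uncoupled photons of total momentum $K$ and energy $\omega\ge0$ replace $H^\sigma$ by $e^{iK\cdot x}H^\sigma e^{-iK\cdot x}+\omega$, so they do not affect the infimum. Finally, $|P_f|\le H_f$ implies
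\begin{equation}\label{eq:free}
 (p-P_f)^2+H_f\ge\tfrac14\min(p^2,|p|),\qquad p\in\R^3 .
\end{equation}

\subsection{A large disc of analyticity}

\begin{proposition}\label{prop:disc}
For each $\epsilon\in(0,1)$ there are $C$ and $\sigma_*>0$ with the following property. Let $\sigma\le\sigma_*$, let $4\sqrt\sigma\le\beta\le\min(1,\sqrt\Lambda)$, and put $\eta=\sigma^{\epsilon/4}$.
\begin{itemize}
\item[(i)] The functions $\Sigma^\sigma(\alpha,\beta)$ and $E^\sigma(\alpha,p)$ extend holomorphically to $|\alpha|<\sigma^\epsilon$, $|p|<1/16$. On this set $|\Sigma^\sigma+\beta^2/4|+|E^\sigma-p^2|\le C\eta$.
\item[(ii)] $E^\sigma$ is an eigenvalue of $T^\sigma(p)$. Its eigenprojection $\Pi(g,p)$ is holomorphic and lies within $C\eta$ of the projection onto the zero-photon space.
\item[(iii)] If $\sigma/4\le\sigma'\le\sigma/2$, then $\Sigma^{\sigma'}$ and $E^{\sigma'}$ extend holomorphically to the same set, and $|\Sigma^{\sigma'}-\Sigma^\sigma|+|E^{\sigma'}-E^\sigma|\le C\sigma$ there.
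\end{itemize}
\end{proposition}

\begin{proof}
We have $|g|<\eta^2$. Choose cutoffs
$$
 \Lambda=\sigma_0>\dots>\sigma_{J-1}=\sigma>\sigma_J=\sigma',
 \qquad \eta\le\sigma_{j+1}/\sigma_j\le\tfrac12 ,
$$
one of which equals $\beta^2/8$. This can be done with $J$ bounded in terms of $\epsilon$, by dividing $[\beta^2/8,\Lambda]$ and $[\sigma,\beta^2/8]$ into geometric progressions. The constants below may grow from one cutoff to the next. Since $J$ is bounded, they depend only on $\epsilon$ and $\kappa$, and we may assume that every quantity $C\eta$ is small.

Let $s$ be one of the $\sigma_j$. Let $L$ be either $T^s(p)$ with $|p|<1/8$, or $H^s$ with $s\le\beta^2/8$. Put $E^0=p^2$ in the first case and $E^0=-\beta^2/4$ in the second, and set
$$
 R^0(z)=(L|_{g=0}-E^0-z)^{-1}.
$$
The eigenprojection $\Pi^0$ of $L|_{g=0}$ for $E^0$ has rank two. If $|K|\le\omega$, $\omega\in\{0\}\cup[s,\infty)$, $|p|<1/8$ and $\Re z\le5s/8$, then
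\begin{equation}\label{eq:elem}
 |\omega+K^2-2p\cdot K-z|\ge c\,(\omega+K^2+|z|).
\end{equation}
To see this for $\omega\ge s$, note that the real part of the expression is at least $(\omega+K^2)/8$, and bound $|z|$ by the triangle inequality. Together with the spectral gap $3\beta^2/16$ of the Coulomb operator, this gives $\|R^0(z)\|\le C/|z|$ for $\Re z\le5s/8$.

We call $L$ \emph{regular} if there is a number $E$, holomorphic in $g$ and $p$, such that $|E-E^0|\le C\eta$ and
\begin{equation}\label{eq:regular}
 \|(L-E-z)^{-1}-R^0(z)\|\le\frac{C\eta}{|z|}
\end{equation}
for all $z\neq0$ with $\Re z\le s/2$. Then $E$ is the unique point of the spectrum with smallest real part. For real parameters it is the ground state energy. It is invariant under orthogonal transformations of $p$. It is even in $g$, because the parity of the photon number maps $g$ to $-g$.

\medskip
\emph{Step 1: Finding the eigenvalue.} Suppose that $E'$ is holomorphic, that $|E'-E^0|\le C\eta$, and that \eqref{eq:regular} holds with $E'$ in place of $E$ on the set
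$$
 \mathcal D_s=\{z:\ \Re z\le5s/8,\ |z|\ge s/8\}.
$$
We show that $L$ is regular, with $|E-E'|\le C\eta s$.

Integration over the circle $|z|=s/8$ gives a holomorphic Riesz projection $\Pi$ with
$$
 \|\Pi-\Pi^0\|\le C\eta,\qquad\|(L-E')\Pi\|\le C\eta s .
$$
Take two orthogonal planes through the origin. In the fibre case let $p$ be real and let both planes contain it. The reflections in these planes act on the electron, its spin and the photons, and they commute with $L$. On the range of $\Pi^0$ they act as two anticommuting Pauli matrices, hence irreducibly. Since $\Pi$ maps this range bijectively onto its own range and commutes with the reflections, Schur's lemma gives $L\Pi=E\Pi$ with $E=\frac12\mathrm{tr}(L\Pi)$. This identity extends to complex $p$ by analytic continuation.

Thus $|E-E'|\le C\eta s$. If $\Re z\le s/2$ and $|z|\ge s/4$, then $z+E-E'\in\mathcal D_s$. This shift changes $R^0(z)$ by at most $C\eta s/|z|^2$, so \eqref{eq:regular} holds at $z$. The function $z\big((L-E-z)^{-1}-R^0(z)\big)$ is holomorphic on $|z|\le s/4$. The maximum principle gives \eqref{eq:regular} in this disc as well.

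\medskip
\emph{Step 2: Adding a shell of photons.} Let $b=\sigma_j$, $s=\sigma_{j+1}$ and $r_j=\frac18-\frac j{16J}$. We prove two implications. If $T^b(p)$ is regular for $|p|<r_j$, then $T^s(p)$ is regular for $|p|<r_{j+1}$. If $H^b$ is regular, then so is $H^s$. In both cases we take for $E'$ the eigenvalue at cutoff $b$.

Let $K$ and $\omega$ be the total momentum and energy of the photons in the shell $s\le|k|<b$. Let $L'$ be the operator $L$ with these photons uncoupled. It commutes with $K$ and $\omega$, and for fixed values of them it equals
$$
 T^b(p-K)+\omega\qquad\text{or}\qquad e^{iK\cdot x}H^be^{-iK\cdot x}+\omega .
$$
Let $z\in\mathcal D_s$, $\tau=|z|+\omega$ and $R'=(L'-E'-z)^{-1}$. For fixed $K$ and $\omega$ we have $\|R^0(z)\|\le C/\tau$, and we claim that
\begin{equation}\label{eq:Rprime}
 \|R'-R^0(z)\|\le C\eta/\tau .
\end{equation}
For the atom, this is the hypothesis at the point $z-\omega$. For the fibre with $\omega\le1/(32J)$, apply the hypothesis to $T^b(p-K)$ at the point
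$$
 z'=z-\omega-E'(p-K)+E'(p).
$$
The corresponding point for $g=0$ is $z_0'=z-\omega-K^2+2p\cdot K$. We have $|z_0'|\ge c\tau$ by \eqref{eq:elem}. Cauchy's estimate for $E'(p)-p^2$ gives $|z'-z_0'|\le C\eta\omega$. Both points have real part at most $5s/8\le b/2$. The free resolvents of $T^b(p-K)$ at these two points differ by at most $C\eta\omega/\tau^2$, and \eqref{eq:Rprime} follows. For $\omega>1/(32J)$, \eqref{eq:elem} gives $\|\cN R^0(z)\|\le C$. In this case \eqref{eq:Rprime} follows from a Neumann series in the interaction and in $E'-E^0$.

The graph norm bound gives $\|\cN R'\|\le C(1+\tau^{-1})$. Hence
$$
 \|\cN^{\frac12}R'\|^2\le\|R'\|\,\|\cN R'\|\le C(1+\tau)\tau^{-2}.
$$
By \eqref{eq:field}, the difference $W=L-L'$ satisfies $\|W\psi\|\le C|g|\,b^{1/2}\|(\omega+b)^{1/2}\cN^{1/2}\psi\|$. Since $\tau\ge\omega$ and $\tau\ge\eta b/8$, we get on the whole space
$$
 \|WR'\|^2\le C|g|^2\sup_{\omega\ge0}\ \frac{\omega+b}\tau\cdot\frac{b(1+\tau)}\tau
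 \le\frac{C|g|^2}{\eta^2}\le C\eta^2 .
$$
Therefore $(L-E'-z)^{-1}=R'(1+WR')^{-1}$ satisfies the assumption of Step 1.

\medskip
\emph{Step 3: Adding the Coulomb potential.} Let $s=\beta^2/8$. Suppose that $T^s(p)$ is regular for $|p|<1/16$, with eigenvalue $E(p)$. We show that $H^s$ is regular, taking $E'=E(0)-\beta^2/4$.

For $z\in\mathcal D_s$ put $\zeta=z-\beta^2/4$. Then $\Re\zeta\le-\beta^2/8$ and $|z|\le3|\zeta|$. Define
$$
 G=(T^s-E(0)-\zeta)^{-1},\quad G^0=(T^s|_{g=0}-\zeta)^{-1},\quad
 \Theta=\min(P^2,|P|)+|\zeta| .
$$
These operators commute with $P$, and
\begin{equation}\label{eq:G}
 \|\Theta G^0\|\le C,\qquad\|\Theta(G-G^0)\|\le C\eta .
\end{equation}
The first bound follows from \eqref{eq:free}. We check the second on each fibre. For $|p|\le1/20$, evenness and Cauchy's estimate give $|E(p)-E(0)-p^2|\le C\eta p^2$. We use \eqref{eq:regular} at the point $\zeta-E(p)+E(0)$ and compare with the point $\zeta-p^2$, as in Step 2. For $|p|>1/20$, \eqref{eq:free} gives $\|\cN G^0\|\le C$, and a Neumann series applies.

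Let $w=(\beta/|x|)^{1/2}$. By Kato's inequality, $w^2\le\frac\pi2\beta|P|\le C\Theta$. Hence \eqref{eq:G} gives
$$
 \|wG^0\|\le C|z|^{-\frac12},\quad\|w(G-G^0)\|\le C\eta|z|^{-\frac12},\quad
 \|w(G-G^0)w\|\le C\eta .
$$
The first two bounds also hold with $w$ on the right, closures being understood. Since $w^2\le H^s|_{g=0}+\beta^2$ and $|z|\ge\beta^2/64$, the operator
$$
 (1-wG^0w)^{-1}=1+wR^0(z)w
$$
is bounded by $C$. So $1-wGw$ is invertible, and the two inverses differ by at most $C\eta$. We now compare the factorized resolvent formula
$$
 (H^s-E'-z)^{-1}=G+Gw\,(1-wGw)^{-1}wG
$$
with the same formula at $g=0$. This gives the assumption of Step 1.

\medskip
To conclude, note that $T^\Lambda(p)=p^2$ is regular. Step 2 shows that all $T^{\sigma_j}(p)$ with $|p|<1/16$ are regular. Steps 3 and 2 show that all $H^{\sigma_j}$ with $\sigma_j\le\beta^2/8$ are regular. This proves (i) and (ii). The bound on $|E-E'|$ at the last cutoff is (iii).
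\end{proof}

\subsection{The binding energy and the renormalized mass}

\begin{proposition}\label{prop:mass}
In the setting of Proposition~\ref{prop:disc}, let $\sigma$ and $\beta$ be small enough and let $0\le\alpha<\sigma^\epsilon$. Then
$$
 \big|\Sigma^\sigma(\alpha,\beta)-E^\sigma(\alpha,0)+\tfrac12m^\sigma(\alpha)\beta^2\big|\le C\beta^4 .
$$
\end{proposition}

\begin{proof}
Write $E(p)=E^\sigma(\alpha,p)$, $t(p)=E(p)-E(0)$ and $a=1/(2m^\sigma(\alpha))$. By rotation invariance and Cauchy's estimate, $a=1+\Or(\eta)$ and
$$
 |t(p)-ap^2|\le|p|^4\qquad\text{for }|p|\le1/20 .
$$
For $|p|>1/20$ we have $t(p)\ge c|p|$, by \eqref{eq:free} and the form bound on the interaction.

\emph{Lower bound.} Let $\phi(p)=1-2p^2$ for $|p|\le1/20$, and $\phi(p)=0$ otherwise. With a smaller $c>0$,
$$
 t(p)\ge ap^2\phi(p)^2+c(1+|p|)(1-\phi(p))^2\qquad\text{for all }p\in\R^3 .
$$
Given a normalized $\psi$ in the form domain, put $\psi_1=\phi(P)\psi$ and $\psi_2=\psi-\psi_1$. The inequalities of Hardy and Kato give
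$$
 \la\psi,|x|^{-1}\psi\ra\le\la\psi_1,|x|^{-1}\psi_1\ra+4\|P\psi_1\|\,\|\psi_2\|
 +\tfrac\pi2\la\psi_2,|P|\psi_2\ra .
$$
Since $T^\sigma\ge E(P)$ and $\|\psi_1\|\le1$, we obtain for small $\beta$
$$
 \la\psi,(H^\sigma-E(0))\psi\ra\ge
 \Big\la\psi_1,\Big((a-C\beta^2)P^2-\frac\beta{|x|}\Big)\psi_1\Big\ra
 \ge-\frac{\beta^2}{4(a-C\beta^2)} .
$$

\emph{Upper bound.} For $|p|\le1/20$, let $\Psi_p$ be the normalized image under $\Pi(g,p)$ of a fixed zero-photon unit vector. For larger $|p|$, put $\Psi_p=\Psi_{p/(20|p|)}$. Then, for all $p,p'\in\R^3$,
$$
 \|\Psi_p-\Psi_{p'}\|\le C|p-p'|,\qquad
 \la\Psi_p,T^\sigma(p)\Psi_p\ra\le E(0)+ap^2+C|p|^4 .
$$
Let $v=u_{\beta/a}$, whose Fourier transform $\hat v$ is positive. We use the normalized trial state $\hat v(p)\Psi_p$. Its Coulomb energy is
$$
 -\frac\beta{2\pi^2}\iint\frac{\hat v(p)\hat v(p')}{|p-p'|^2}
 \Big(1-\frac12\|\Psi_p-\Psi_{p'}\|^2\Big)\d p\,\d p' .
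$$
Hence
$$
 \Sigma^\sigma\le E(0)-\frac{\beta^2}{4a}+C\|\Delta v\|^2+C\beta\|\hat v\|_{L^1}^2 .
$$
By scaling, the last two terms are $\Or(\beta^4)$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main-1}}\label{S-proof}

\subsection{Removal of the infrared cutoff}

\begin{proposition}\label{prop:IR}
\ \begin{itemize}
\item[(a)] For each $l$ and small $\beta>0$, the coefficients $\cE_l^\sigma(\beta)$, $d_l^\sigma$, $m_l^\sigma$ have limits $\cE_l(\beta)$, $d_l$, $m_l$ as $\sigma\to0$. If $\sigma$ is small and $4\sqrt\sigma\le\beta$, they differ from their limits by at most $C_l\,\sigma^{1/2}$.
\item[(b)] As $\beta\to0$, we have $\cE_l(\beta)=d_l-\frac12m_l\beta^2+\Or(\beta^{7/2})$.
\item[(c)] Put $\cE_l(0)=d_l$. For each $N\ge1$ and all sufficiently small $\alpha,\beta\ge0$,
$$
 \Big|\Sigma(\alpha,\beta)-\sum_{l<N}\cE_l(\beta)\alpha^l\Big|\le C_N\,\alpha^N,
$$
with $C_N$ independent of $\beta$.
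\end{itemize}
\end{proposition}

\begin{proof}
In (a) and (b) we may assume $l\ge1$.

(a) Use Proposition~\ref{prop:disc} with $\epsilon=1/(2l)$. By Cauchy's estimate, each coefficient changes by at most $C\sigma^{1/2}$ when $\sigma$ is replaced by $\sigma'\in[\sigma/4,\sigma/2]$. Every smaller cutoff is reached by such steps, and the changes form a geometric series.

(b) Take $\sigma=\beta^8$ and $\epsilon=1/(32l)$. The function
$$
 f(\alpha)=\Sigma^\sigma(\alpha,\beta)-E^\sigma(\alpha,0)+\tfrac12m^\sigma(\alpha)\beta^2
$$
is holomorphic and uniformly bounded on $|\alpha|<\sigma^\epsilon$. On $[0,\sigma^{2\epsilon}]$ it differs by $\Or(\sigma)$ from its Taylor polynomial of degree $32l$. By Proposition~\ref{prop:mass}, this polynomial is $\Or(\beta^4)$ on that interval. All norms on polynomials of a given degree are equivalent. After rescaling the interval to $[0,1]$, we see that the $l$-th Taylor coefficient of $f$ is $\Or(\beta^4\sigma^{-2l\epsilon})=\Or(\beta^{7/2})$. Now apply (a).

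(c) Take $\sigma=\alpha^{2N}$ and $\epsilon=1/(4N)$, so that $\sigma^\epsilon=\alpha^{1/2}$. For $\beta\ge4\alpha^N$, Cauchy's estimate gives
$$
 \Sigma^\sigma(\alpha,\beta)=\sum_{l<2N}\cE_l^\sigma(\beta)\alpha^l+\Or(\alpha^N).
$$
By \eqref{eq:crude} and (a), removing $\sigma$ on both sides costs $\Or(\alpha^N)$. By (b), the terms with $l\ge N$ are also $\Or(\alpha^N)$. For $\beta<4\alpha^N$, compare with $\beta'=4\alpha^N$, using \eqref{eq:crude} and (b).
\end{proof}

It remains to expand each $\cE_l(\beta)$ to all orders in $\beta$.

\subsection{Functions with expansions in powers and logarithms}

Consider functions of positive variables $y_1,\dots,y_m$, called \emph{scales}, and of a variable $\theta$ in a product $X$ of spheres and compact intervals. Put $y_0=1$. To each arrangement $y_{(0)},\dots,y_{(m)}$ of the symbols $y_0,\dots,y_m$ we associate the ratios
$$
 t_i=y_{(i-1)}/y_{(i)},\qquad i=1,\dots,m .
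$$
No inequality between the scales is imposed, so the $t_i$ are global coordinates on $(0,\infty)^m$. We call $\{(t,\theta)\}=[0,\infty)^m\times X$ the \emph{chart} of the arrangement. If $y$ stands before $y'$, then $y/y'$ is a product of some of the $t_i$.

A function is \emph{smooth} if it has a $C^\infty$ extension to every chart. It is \emph{monomial} if, in every chart, it is a product of integer powers of the $t_i$ times a strictly positive $C^\infty$ function.

A function $f$ belongs to the class $\cP_d$ if the following holds. For every chart and every $R\ge1$ there is an integer $M\ge0$ such that, for every $N$, one can write
\begin{equation}\label{eq:class}
 f=(t_1\cdots t_m)^{-M}\sum_{k_1+\dots+k_m\le d}f_k(t,\theta)\prod_{i=1}^m\log^{k_i}t_i
 \qquad\text{on }(0,R]^m\times X,
\end{equation}
with $f_k\in C^N([0,R]^m\times X)$. The $f_k$ may depend on $N$. The following rules are direct consequences of the definitions.
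\begin{itemize}
\item[(R1)] Smooth and monomial functions lie in $\cP_0$, and $\cP_d\cP_{d'}\subset\cP_{d+d'}$. By a partition of unity, it suffices to check \eqref{eq:class} near each point of each chart.
\item[(R2)] A function $(\sum c_iy_i^2)^{1/2}$, with constants $c_i\ge0$ not all zero, is monomial: factor out the last scale which occurs in it. A monomial function which is bounded near a point of a chart is smooth near that point.
\item[(R3)] In \eqref{eq:class}, replace the $t_i$ by bounded monomial functions of new coordinates, and $\theta$ by a smooth function of them. The result again has the form \eqref{eq:class}, with the same $d$. In particular, $f$ stays in $\cP_d$ when we add a scale on which it does not depend.
\end{itemize}

The next lemma is an elementary case of Melrose's push-forward theorem \cite{Melrose}. We prove it in the Appendix.

\begin{lemma}\label{lem:int}
Let $f\in\cP_d$ depend on the scales $y_1,\dots,y_m,y$.
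\begin{itemize}
\item[(i)] The integral of $f$ against a finite measure, over a component of $\theta$ or over $y$ in a compact subinterval of $(0,\infty)$, lies in $\cP_d$.
\item[(ii)] Let $y',y''\in\{0,\infty,y_0,\dots,y_m\}$. If $\int_{y'}^{y''}f\,\d y/y$ converges absolutely for all values of the other variables, then it lies in $\cP_{d+1}$.
\end{itemize}
\end{lemma}

\subsection{The Coulomb resolvent}

We work in momentum space. For a function of $\beta$, $\sigma$, $p$ and of $n$ photon momenta $k_i$, we take as scales
$$
 \beta,\qquad y_\sigma=(\sigma/\Lambda_0)^{\frac12},\qquad|p|,\qquad y_i=(|k_i|/\Lambda_0)^{\frac12}.
$$
The variable $\theta$ consists of the directions of $p$ and of the $k_i$. Put $K=\sum k_i$ and $\omega=\sum|k_i|$. Fix $\chi\in C_c^\infty([0,\infty))$ equal to $1$ on $[0,\Lambda]$. For $n\ge1$ let
$$
 \cR_n=\prod_{i=1}^n\chi(|k_i|)\ \Big((P-K)^2-\frac\beta{|x|}+\frac{\beta^2}4+\omega\Big)^{-1}.
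$$
Let $\cR_0$ be the reduced resolvent of $-\Delta-\beta/|x|$ at $-\beta^2/4$.

\begin{lemma}\label{lem:res}
Let $f\in\cP_d$ be square integrable in $p$ for all values of the other variables. Then $\cR_nf\in\cP_{d+2}$.
\end{lemma}

\begin{proof}
Let first $n\ge1$. Put
\begin{gather*}
 \lambda=(\omega+\beta^2/4)^{\frac12},\qquad\nu=\frac\beta{2\lambda},\qquad
 \delta=\frac{2\lambda|p-p'|}{(DD')^{1/2}},\\
 D=(p-K)^2+\lambda^2,\qquad D'=(p'-K)^2+\lambda^2 .
\end{gather*}
By Lemma~\ref{lem:green}, after a translation by $K$, we have $\delta\le2$, and $\cR_nf$ is the product of $\prod\chi(|k_i|)$ and
\begin{equation}\label{eq:green}
 \frac{f(p)}D+\int\Big[\frac\beta{2\pi^2DD'|p-p'|^2}
 +\frac{\beta^2\lambda}{\pi^2D^2D'^2}\Big(\frac1{1-\nu}+I(\nu,\delta)\Big)\Big]f(p')\,\d p' .
\end{equation}
By the same lemma, $I$ has the form \eqref{eq:class} with $d=1$, $t=\delta\in(0,2]$ and $\theta=\nu\in[0,1]$.

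The factor $\prod\chi(|k_i|)$ is smooth. So we need only consider points of a chart near which all $y_i$ are bounded. By (R2), $\lambda$ is monomial, and $y_i$, $y_i/\lambda$ and $\nu$ are smooth there. Hence $K/\lambda$ is smooth. Also $(1-\nu)^{-1}=\lambda^2(1+\nu)/\omega$ is monomial. With $\rho=(p^2+\lambda^2)^{1/2}$, the function
$$
 \frac D{\rho^2}=\Big|\frac p\rho-\frac\lambda\rho\,\frac K\lambda\Big|^2+\frac{\lambda^2}{\rho^2}
$$
is smooth. It has no zeros, since $|p|/\rho=1$ wherever $\lambda/\rho=0$. Thus $D$ is monomial, and the first term of \eqref{eq:green} contributes a function in $\cP_d$.

Let $\xi\in C_c^\infty([0,\frac12))$ equal $1$ near $0$. We split the integral with the cutoff $\xi(|p-p'|/|p|)$.

In the part containing $1-\xi$, we add the scale $|p'|$ and the direction of $p'$ to the variables. The vector $(p,p')/(p^2+p'^2)^{1/2}$ is smooth. Hence $1-\xi$ is smooth, and $|p-p'|$ is monomial near its support.

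In the part containing $\xi$, we write $p'=p+q$ and add the scale $|q|$ and the direction of $q$. Then $\xi$ is smooth. Near its support, $|p'|/|p|$ is smooth and positive, and the direction of $p'$ is smooth.

In both parts, near the support of the cutoff, $|p-p'|$ and $D'$ are monomial, and $\delta$ is monomial and bounded. By (R3), $f(p')$ has the form \eqref{eq:class} with degree $d$, and $I(\nu,\delta)$ has this form with degree $1$. Both integrands therefore lie in $\cP_{d+1}$.

The integrals converge absolutely for $p\ne0$. Indeed, the kernel is integrable near $p'=p$, where $f$ is continuous, and it is square integrable elsewhere. Lemma~\ref{lem:int} now gives the claim.

For $n=0$, the reduced resolvent is the constant term of the Laurent expansion of \eqref{eq:green} at $\omega=0$, with $K=0$. Only the term containing $(1-\nu)^{-1}$ has a pole. Its constant term is a linear combination of $\beta^3D^{-2}D'^{-2}$, $\beta^5D^{-3}D'^{-2}$ and $\beta^5D^{-2}D'^{-3}$. In the other terms we set $\lambda=\beta/2$ and $\nu=1$. The same argument applies to this kernel.
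\end{proof}

\subsection{The Rayleigh-Schr\"odinger coefficients}

\begin{proposition}\label{prop:RS}
For $l\ge1$ and $\sigma<\Lambda_0$, the coefficient $\cE_l^\sigma(\beta)$ agrees with a function of the scales $\beta$, $y_\sigma$ which belongs to $\cP_{6l-2}$.
\end{proposition}

\begin{proof}
Write $H^\sigma=H_0+gH_1+g^2H_2$, where
$$
 H_1=-2(P-P_f)\cdot A+\gamma S\cdot B,\qquad H_2=\ :\!A^2\!: .
$$
Let $\psi_0$ be the ground state of $H_0$ given by $(p^2+\beta^2/4)^{-2}$ times a fixed spinor and the vacuum. Then $\psi_0\in\cP_0$, and $\|\psi_0\|^{-2}$ is a constant times $\beta^5$. By the symmetry used in Step 1 of Proposition~\ref{prop:disc}, the eigenvalue does not split for small $g$. So there is an eigenvector $\sum g^j\psi_j$, with eigenvalue $\sum g^je_j$, such that $\Pi^0\psi_j=0$ for $j\ge1$. We have $\cE_l^\sigma(\beta)=e_{2l}$. With $\psi_{-1}=0$ and $F_j=H_1\psi_{j-1}+H_2\psi_{j-2}$, the recursion is
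\begin{equation}\label{eq:RS}
 e_j=\frac{\la\psi_0,F_j\ra}{\|\psi_0\|^2},\qquad
 \psi_j^{(n)}=-\cR_n\Big(F_j^{(n)}-\sum_{0<i<j}e_i\,\psi_{j-i}^{(n)}\Big).
\end{equation}
The superscript $(n)$ denotes the $n$-photon component, with the factor $\kappa(|k_i|)/(2\pi|k_i|^{1/2})$ removed for each photon. It vanishes for $n>j$.

We regard these components as transverse tensor fields, so that no polarization vectors occur. A creation operator multiplies by entries of $1-k\otimes k/|k|^2$ or by components of $k$, and then symmetrizes. It preserves each $\cP_d$, and so does multiplication by $p-K$.

An annihilation operator multiplies by factors of the same kind and integrates against $\kappa^2(|k|)\,\d k/(4\pi^2|k|)$ over $|k|\ge\sigma$. Up to a constant, the radial part of this integral is
$$
 \int_{y_\sigma}^1(\,\cdots)\,y^4\,\frac{\d y}y
 +\int_1^{\sqrt{\Lambda/\Lambda_0}}(\,\cdots)\,\kappa^2(\Lambda_0y^2)\,y^3\,\d y .
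$$
By Lemma~\ref{lem:int}, it maps $\cP_d$ into $\cP_{d+1}$. These formulas define the recursion for all positive values of the scales. The factors $\chi$ in $\cR_n$ have no effect on the components for $|k_i|\le\Lambda$. By induction, $(1+p^2)\psi_j^{(n)}$ is square integrable in $p$, locally uniformly in the other variables.

We show by induction that $\psi_j^{(n)}\in\cP_{3j-n}$, and that $e_j\in\cP_{3j-2}$ for $j\ge1$. Assume this below order $j$. The contributions to $F_j^{(n)}$ are as follows.
\begin{itemize}
\item The creation part of $H_1$ gives a function in $\cP_{3j-n-2}$. It is absent for $n=0$.
\item The annihilation part of $H_1$ gives a function in $\cP_{3j-n-3}$.
\item The three parts of $H_2$ give functions in $\cP_{3j-n-4}$.
\end{itemize}
Thus $F_j^{(0)}\in\cP_{3j-3}$, and integration over $p$ gives $e_j\in\cP_{3j-2}$. The products $e_i\psi^{(n)}_{j-i}$ lie in $\cP_{3j-n-2}$. Lemma~\ref{lem:res} and \eqref{eq:RS} complete the induction.
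\end{proof}

\subsection{End of the proof of Theorem~\ref{thm:main-1}}

Fix $l\ge1$ and an integer $n\ge2$, and take $\sigma=\Lambda_0\beta^{2n}$. In the chart of the arrangement $(y_\sigma,\beta,1)$ we have $t_1=\beta^{n-1}$ and $t_2=\beta$. Insert these values in the representation \eqref{eq:class} of $\cE_l^\sigma(\beta)$, with $N>n(M+1)$, and apply Taylor's formula in $\beta$. By Proposition~\ref{prop:IR}(a), replacing $\cE_l^\sigma$ with $\cE_l$ costs $\Or(\beta^n)$. We obtain
\begin{equation}\label{eq:El}
 \cE_l(\beta)=\sum_{-nM\le j<n}\ \sum_{k=0}^{6l-2}a_{ljk}\,\beta^j\log^k\beta^{-1}+\Or(\beta^{n-\frac12}).
\end{equation}
The coefficients of such an expansion are unique. Hence they are real and do not depend on $n$. By Proposition~\ref{prop:IR}(b), the terms with $j\le3$ reduce to $d_l-\frac12m_l\beta^2$.

Now use Proposition~\ref{prop:IR}(c) with $N+1$ in place of $N$. Insert $\cE_0(\beta)=-\beta^2/4$, and insert \eqref{eq:El} with $n=N+1$ for $1\le l\le N$. All terms with $l+j>N$ are $\Or((\alpha+\beta)^{N+1/2})$. This proves \eqref{eq:main}. \qed

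\subsection{Proof of Theorem~\ref{thm:main-2}}

Lemma~\ref{lem:one} in the Appendix gives $\cE_1(\beta)$ up to $o(\beta^4)$. By uniqueness of the coefficients in \eqref{eq:El}, we can read off $m_1$ and all $a_{14k}$ from it. \qed

\appendix
\section*{Appendix}
\setcounter{section}{1}
\setcounter{subsection}{0}
\setcounter{lemma}{0}

\subsection{Proof of Lemma~\ref{lem:int}}

For a component of $\theta$, part (i) follows by differentiating under the integral sign. If $y$ lies in a compact interval, place it next to $y_0$ in the arrangement. By (R3) it can then be treated as a component of $\theta$.

For (ii), fix an arrangement of $y_0,\dots,y_m$. The oriented integral is a signed sum of integrals from $0$ to $y_{(0)}$, from $y_{(i-1)}$ to $y_{(i)}$, and from $y_{(m)}$ to $\infty$. In each of them we use the chart in which $y$ is inserted at the corresponding place.

\emph{The two end intervals.} The new coordinate is $s=y/y_{(0)}$ or $s=y_{(m)}/y$. It runs over $(0,1]$, and the other coordinates are unchanged. The integrand is a sum of terms $s^{-M-1}\Phi(s,t,\theta)\log^bs$ with $\Phi\in C^N$, multiplied by powers and logarithms of the $t_i$. Integrate over $[\rho,1]$ and expand each $\Phi$ in $s$ to order $M$.

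As $\rho\to0$, the remainders give functions of class $C^{N-M-1}$ in $(t,\theta)$. The Taylor terms give functions of the same class which are independent of $\rho$, plus a linear combination of the functions $\rho^{-i}\log^k\rho$ with $i,k\ge0$ not both zero. The whole integral has a limit, so the sum of these combinations vanishes. The result has the form \eqref{eq:class} with degree $d$.

\emph{An inner interval.} Write $t=t_i$. This coordinate is replaced by $s=y/y_{(i)}$ and $s'=y_{(i-1)}/y$, where $ss'=t$. The prefactor in \eqref{eq:class} does not depend on $s$, and $\log s'=\log t-\log s$. We suppress the other variables. It suffices to show that
\begin{equation}\label{eq:inner}
 \int_t^1\Phi(s,t/s)\log^bs\,\frac{\d s}s,\qquad\Phi\in C^{3n},
\end{equation}
is a polynomial of degree at most $b+1$ in $\log t$, with $C^{n-1}$ coefficients. We have
$$
 \Phi(s,s')=\Phi(s,0)+\Phi(0,s')-\Phi(0,0)+ss'\,\Phi_1(s,s'),
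$$
where $\Phi_1\in C^{3n-2}$. Repeating this $n$ times gives
$$
 \Phi=\sum_{j<n}t^j\big(\phi_j(s)+\tilde\phi_j(s')\big)+t^n\Phi_n(s,s'),
$$
with all functions on the right of class $C^n$.

The derivatives of order $r<n$ of the integral \eqref{eq:inner} for $\Phi_n$ are $\Or(t^{-r}(1+|\log t|)^{b+1})$. After multiplication by $t^n$, this integral is therefore $C^{n-1}$ up to $t=0$. For a function $\phi(s)=\phi(0)+s\varphi(s)$, the integral equals
$$
 -\phi(0)\frac{\log^{b+1}t}{b+1}+\int_0^1\varphi(s)\log^bs\,\d s
 -t\int_0^1\varphi(tv)\log^b(tv)\,\d v ,
$$
which has the required form. The substitution $s\mapsto t/s$ reduces the terms $\tilde\phi_j(s')$ to this case. \qed

\subsection{The Coulomb Green function}

Formula \eqref{eq:green} is due to Schwinger \cite{Schwinger}. We recall its derivation to fix the constants.

\begin{lemma}\label{lem:green}
Let $K=0$ and $\lambda>\beta/2$, and use the notation of Lemma~\ref{lem:res}. Then $\delta\le2$, and $(-\Delta-\beta/|x|+\lambda^2)^{-1}f$ is given by \eqref{eq:green}, with
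$$
 I(\nu,\delta)=\int_0^1s^{-\nu}\Big(\frac1{(1-s)^2+s\delta^2}-1\Big)\d s .
$$
For $\nu\in[0,1]$ and $\delta\in(0,2]$, this function is $\Or(\delta^{-1})$ and has the form \eqref{eq:class} with $d=1$, $t=\delta$ and $\theta=\nu$.
\end{lemma}

\begin{proof}
The map $p\mapsto(2\lambda p,\lambda^2-p^2)/D$ sends $\R^3$ into the unit sphere of $\R^4$. The surface measure is $(2\lambda/D)^3\d p$, and the images of $p$ and $p'$ are at distance $\delta$. Under the induced unitary map, $Q=D^{-1/2}\beta|x|^{-1}D^{-1/2}$ becomes the operator with kernel $\nu/(2\pi^2\delta^2)$. Let $Y_n$ be the projection onto the spherical harmonics of degree $n-1$. The generating function of their kernels is
$$
 \frac1{2\pi^2}\,\frac1{(1-s)^2+s\delta^2}=\sum_{n\ge1}\frac{s^{n-1}}n\,Y_n .
$$
Thus $Q=\sum(\nu/n)Y_n$, and
$$
 (1-Q)^{-1}=1+Q+\nu^2\int_0^1s^{-\nu}\sum_{n\ge1}\frac{s^{n-1}}n\,Y_n\,\d s .
$$
The resolvent is $D^{-1/2}(1-Q)^{-1}D^{-1/2}$. Returning to $\R^3$ gives \eqref{eq:green}.

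Split the integral defining $I$ by a smooth partition of unity which separates $s=0$ from $s=1$. The bracket vanishes at $s=0$, so the first part is $C^\infty$ on $[0,1]\times[0,2]$. In the second part, the term $-1$ also gives a $C^\infty$ function. In the remaining term substitute $v=(1-s)/\sqrt s$. It becomes
$$
 \int_0^\infty\frac{c(v,\nu)}{v^2+\delta^2}\,\d v ,
$$
where $c$ is $C^\infty$ and vanishes for large $v$. This is $\Or(\delta^{-1})$. It lies in $\cP_1$ by Lemma~\ref{lem:int}, applied with the scales $\delta$ and $v$.
\end{proof}

\subsection{Computation of the term $\cE_1(\beta)$}

The starting formula below is the second order expression of \cite{HS}.

\begin{lemma}\label{lem:one}
As $\beta\to0$,
\begin{equation*}
\begin{split}
 \cE_1(\beta)={}&-\frac{2\gamma^2}\pi\int_0^\infty\frac{\kappa^2\omega^2}{1+\omega}\,\d\omega
 -\frac{2\beta^2}{3\pi}\int_0^\infty\kappa^2\Big(\frac1{1+\omega}+\frac{\gamma^2\omega^2}{(1+\omega)^3}\Big)\d\omega\\
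 &+\frac{2\beta^4}{3\pi}\big(\log\beta^{-2}-\log k_0+C_\kappa\big)+o(\beta^4).
\end{split}
\end{equation*}
\end{lemma}

\begin{proof}
By rotation invariance, we may take the photon momentum along the third axis, with length $\omega$, and the polarization along the first axis. We rescale $x$ by $\beta$ and put
$$
 s=\omega+\omega^2,\qquad R=(\beta^2h+s)^{-1},\qquad\tilde R=(\beta^2h+s-2\beta\omega P_3)^{-1}.
$$
The operator $\tilde R$ is unitarily equivalent to $(\beta^2h+\omega)^{-1}$, so $\|\tilde R\|\le1/\omega$. Let $f_i=\beta^2\la P_iu_1,\tilde RP_iu_1\ra$. The cross terms between $A$ and $B$ vanish by the reflection $x_1\mapsto-x_1$. Therefore \eqref{eq:RS} gives, as $\sigma\to0$,
$$
 \cE_1(\beta)=-\frac2\pi\int_0^\infty\kappa^2\omega\,\big(4f_1+\gamma^2\omega^2\la u_1,\tilde Ru_1\ra\big)\,\d\omega .
$$
We use the identity
\begin{equation}\label{eq:resid}
 \tilde R=R+2\beta\omega\,RP_3R+4\beta^2\omega^2\,RP_3\tilde RP_3R .
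\end{equation}
By parity, the middle term has zero expectation in $u_1$ and in $P_iu_1$. Since $Ru_1=u_1/s$, we get $\la u_1,\tilde Ru_1\ra=s^{-1}+4\omega^2s^{-2}f_3$. The term $s^{-1}$ gives the first term of the lemma. What remains is
\begin{equation}\label{eq:rest}
 -\frac8\pi\int_0^\infty\kappa^2\Big(\omega f_1+\frac{\gamma^2\omega^2}{(1+\omega)^2}\,\omega f_3\Big)\d\omega .
\end{equation}

From $u_1=(8\pi)^{-1/2}e^{-|x|/2}$ one finds
$$
 \|P_iu_1\|^2=\|h^{\frac12}P_iu_1\|^2=\tfrac1{12},\qquad
 \|P_3P_1u_1\|^2=\tfrac1{48},\qquad\|P_3^2u_1\|^2=\tfrac1{16}.
$$
Let $\mu$ be the spectral measure of $h$ in the unit vector $\sqrt{12}\,h^{1/2}P_iu_1$. It does not depend on $i$ and is supported in $[3/16,\infty)$. Since $P_iu_1\in H^{5/4}(\R^3)$, it has a finite moment of order $1/4$. By definition, $\int\log\tau\,\d\mu(\tau)=\log k_0-\log4$.

For fixed $\omega$, as $\beta\to0$, we have $\tilde R\to1/s$ strongly and $RP_iu_1\to P_iu_1/s$ in $H^1$. Also $\|RP_iu_1\|_{H^1}\le C/s$. Hence \eqref{eq:resid} and $R=s^{-1}-s^{-1}\beta^2hR$ give
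\begin{equation}\label{eq:fi}
 12\,\omega f_i=\frac{\beta^2}{1+\omega}-\frac{\beta^4}{1+\omega}\int\frac{\d\mu(\tau)}{\beta^2\tau+s}
 +\beta^4\Big(\frac{c_i}{(1+\omega)^3}+o(1)\Big),
\end{equation}
with $c_1=1$ and $c_3=3$. The term $o(1)$ is uniformly bounded on $(0,\Lambda]$ and tends to zero pointwise.

In the part of \eqref{eq:rest} containing $\gamma^2$, dominated convergence applies directly. The coefficient of $2\beta^4/(3\pi)$ tends to
$$
 \gamma^2\int_0^\infty\kappa^2\Big(\frac\omega{(1+\omega)^4}-\frac{3\omega^2}{(1+\omega)^5}\Big)\d\omega ,
$$
which is the last term of $C_\kappa$.

For the other part, subtract $\int_0^1(z+\omega)^{-1}\d\omega$ and use dominated convergence to obtain
$$
 \lim_{z\downarrow0}\Big(\int_0^\infty\frac{\kappa^2\,\d\omega}{(1+\omega)(z+s)}+\log z\Big)
 =-1-\int_0^\infty\frac{1-\kappa^2}{\omega(1+\omega)^2}\,\d\omega .
$$
For $z=\beta^2\tau$ and $\beta\le1$, the expression in parentheses is bounded in absolute value by $C+\log(1+\tau)$. So we may integrate this limit against $\mu$. The coefficient of $2\beta^4/(3\pi)$ in this part is therefore
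$$
 \log\beta^{-2}-\log k_0+\log4-1-\int_0^\infty\frac{1-\kappa^2}{\omega(1+\omega)^2}\,\d\omega
 -\int_0^\infty\frac{\kappa^2\,\d\omega}{(1+\omega)^3}+o(1).
$$
Since $\int_0^\infty(1+\omega)^{-3}\d\omega=\frac12$, this gives the other terms of $C_\kappa$. The first term of \eqref{eq:fi} gives the $\beta^2$ term of the lemma.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BFP1} V. Bach, J. Fr\"ohlich, A. Pizzo, \emph{Infrared-finite algorithms in QED: the groundstate of an atom interacting with the quantized radiation field}, Comm. Math. Phys. 264 (2006).

\bibitem{BFP2} V. Bach, J. Fr\"ohlich, A. Pizzo, \emph{Infrared-finite algorithms in QED II. The expansion of the groundstate of an atom interacting with the quantized radiation field}, Adv. Math. 220 (2009).

\bibitem{BFS} V. Bach, J. Fr\"ohlich, I. M. Sigal, \emph{Spectral analysis for systems of atoms and molecules coupled to the quantized radiation field}, Comm. Math. Phys. 207 (1999).

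\bibitem{BCVV} J.-M. Barbaroux, T. Chen, V. Vougalter, S. Vugalter, \emph{Quantitative estimates on the binding energy for Hydrogen in non-relativistic QED}, Ann. Henri Poincar\'e 11 (2010); arXiv:0903.1854.

\bibitem{BV1} J.-M. Barbaroux, S. Vugalter, \emph{Non analyticity of the ground state energy of the Hamiltonian for Hydrogen atom in nonrelativistic QED}, J. Phys. A 43 (2010); arXiv:1006.0102.

\bibitem{BV2} J.-M. Barbaroux, S. Vugalter, \emph{Quantitative estimates on the binding energy for Hydrogen in non-relativistic QED. II. The spin case}, arXiv:1306.4464.

\bibitem{Bethe} H. A. Bethe, \emph{The electromagnetic shift of energy levels}, Phys. Rev. 72 (1947).

\bibitem{BHL} G. Br\"aunlich, D. Hasler, M. Lange, \emph{On asymptotic expansions in spin boson models}, arXiv:1608.06270.

\bibitem{EGS} M. I. Eides, H. Grotch, V. A. Shelyuto, \emph{Theory of light hydrogenlike atoms}, Phys. Rep. 342 (2001).

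\bibitem{GH} M. Griesemer, D. Hasler, \emph{Analytic perturbation theory and renormalization analysis of matter coupled to quantized radiation}, Ann. Henri Poincar\'e 10 (2009).

\bibitem{GLL} M. Griesemer, E. H. Lieb, M. Loss, \emph{Ground states in non-relativistic quantum electrodynamics}, Invent. Math. 145 (2001).

\bibitem{HS} C. Hainzl, R. Seiringer, \emph{Mass renormalization and energy level shift in non-relativistic QED}, Adv. Theor. Math. Phys. 6 (2002), 847--871.

\bibitem{HH1} D. Hasler, I. Herbst, \emph{Convergent expansions in non-relativistic QED: analyticity of the ground state}, arXiv:1005.3522.

\bibitem{HH2} D. Hasler, I. Herbst, \emph{Smoothness and analyticity of perturbation expansions in QED}, arXiv:1007.0969.

\bibitem{Hepp} K. Hepp, \emph{Proof of the Bogoliubov-Parasiuk theorem on renormalization}, Comm. Math. Phys. 2 (1966).

\bibitem{HiSp} F. Hiroshima, H. Spohn, \emph{Mass renormalization in nonrelativistic QED}, arXiv:math-ph/0310043.

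\bibitem{LS} E. H. Lieb, R. Seiringer, \emph{Equivalence of two definitions of the effective mass of a polaron}, J. Stat. Phys. 154 (2014); arXiv:1304.1780.

\bibitem{Melrose} R. B. Melrose, \emph{Calculus of conormal distributions on manifolds with corners}, Internat. Math. Res. Notices (1992), no. 3.

\bibitem{Pizzo} A. Pizzo, \emph{One-particle (improper) states in Nelson's massless model}, Ann. Henri Poincar\'e 4 (2003).

\bibitem{Schwinger} J. Schwinger, \emph{Coulomb Green's function}, J. Math. Phys. 5 (1964).

\end{thebibliography}

\end{document}
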